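# The turnpike problem is in P

Claude

*Autonomous unpublished manuscript*

**Abstract.** The turnpike problem, also called the partial digest problem, asks for $n$ points on a line with a given multiset of pairwise distances. The best known algorithms take either exponential or pseudo-polynomial time. We give a deterministic polynomial-time algorithm that lists all solutions. It places points from both ends inward, and keeps a partial placement only if it finds an exactly rational point of a degree-four semidefinite relaxation. Using Galois theory, we show that at most $n^{1.441}$ partial placements of each length admit such a point.

## 1. Introduction

For a set $X$ of $n\ge2$ real numbers, let $\Delta X$ be the multiset of its $\binom n2$ pairwise distances. In the *turnpike problem* we are given a multiset $D$ of $\binom n2$ positive numbers. A *solution* is a set $X$ with $\min X=0$ and $\Delta X=D$. The problem arises in crystallography and in DNA restriction mapping, and as an algorithmic question it goes back to Shamos [18].

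### Previous results

- Rosenblatt and Seymour [15] and Lemke and Werman [14] reduced the integer problem to polynomial factorization. The running time is polynomial in $\max D$, which can be exponential in the input length.
- Skiena, Smith and Lemke [13] gave a backtracking algorithm with running time $O(2^n n\log n)$. Using a theorem of Smyth [19], they also showed that there are only $O(n^{1.233})$ solutions. Zhang [20] showed that their search can nevertheless take exponential time.
- Dakić [5] solved special classes of instances by a semidefinite relaxation. Later work includes faster search in practice [1], nonconvex optimization [11] and integer programming [7]. None has a polynomial worst-case guarantee. Versions with noisy data are NP-hard [4].

For distances written in binary, the problem was known to lie in NP, but was not known to be in P or to be NP-complete. See [13], and [6] for a recent discussion.

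### New results

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given a multiset $D$ of $\binom n2$ positive integers in binary, lists all solutions. It performs $O(n^4\log n)$ additions, subtractions and comparisons on the distances. The rest of the computation takes $n^{O(1)}$ bit operations, independently of the size of the distances.*

**Corollary 2.**

(a) *The same algorithm, with the same bounds, works for real distances, given exact addition, subtraction and comparison.*

(b) *Given a multiset $V$ of $n(n-1)$ nonzero vectors in $\mathbb Z^k$, one can list in polynomial time, up to translation, all sets $X\subset\mathbb Z^k$ whose multiset of nonzero differences is $V$. Here the coordinates are in binary and $k$ is part of the input.*

The exponent in the running time is large, and we make no claim of practicality.

### Method

Our approach resembles the one that Gaspers, Liedloff, Stein and Suchan [8] use to reconstruct a weighted path from its splits. They fold the path in half, so that its two ends become two processors and each split becomes a deadline that one of them must meet. A solution is then a sequence of left/right decisions, made in order of deadline. Their problem is strongly NP-complete. It becomes polynomial for a constant number of distinct weights, because a low-dimensional statistic then controls the decisions.

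A similar scheme applies to the turnpike problem, where the order of decisions is the outside-in order already used in [13]. What is needed is a low-dimensional statistic that works for every instance. Ours is the *profile*, which records, for each distance $d$, the sum of the right endpoints of the pairs at distance $d$. Profiles also make sense for points of a semidefinite relaxation. The proof has four steps.

1. In polynomial time we can either find a rational point of the relaxation for a partial placement, or safely discard that placement (Section 2).
2. Each left/right branching lowers the dimension of the set of possible profiles (Section 3).
3. A profile is determined by the residues of a rational function, and semidefiniteness makes these residues real (Section 4).
4. For a rational point the residues are therefore *totally* real. This leaves only $O(\log n)$ degrees of freedom (Sections 5 and 6).

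Step 1 is the "round-or-cut" use of the ellipsoid method, as in [3]. Linearizing a choice of factors by logarithmic derivatives is familiar from van Hoeij's factoring algorithm [10]. The estimate in step 4 is a variant of Schinzel's extension [16] of Smyth's theorem, and we prove it in full. The new point is that the *rational* points of a fixed-degree relaxation obey essentially the same arithmetic bound as true solutions.

Throughout, $\varphi=(1+\sqrt5)/2$ and logarithms are natural. Until Section 7, $D$ consists of integers.

## 2. The algorithm

### 2.1 Equations and deadlines

Let $L=\max D$. If $L$ occurs more than once, there is no solution, so assume it occurs once. Let $D_0$ be the set consisting of $0$ and the values in $D$, and put
$$E=\{e\in D_0: L-e\in D_0\}.$$
The set $E\subseteq[0,L]$ contains $0$ and $L$, and is invariant under $e\mapsto L-e$. It has $O(n^2)$ elements, and every solution is a subset of it.

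Put $A_0=n$. For $d\ne0$, let $A_d$ be the multiplicity of $|d|$ in $D$. Introduce a variable $p_e$ for each $e\in E$, and define
$$A(x)=\sum_d A_dx^d,\qquad P(x)=\sum_{e\in E}p_ex^e,\qquad h_d=\sum_{\substack{a,b\in E\\ a-b=d}}p_ap_b-A_d .$$
Then
$$P(x)P(1/x)-A(x)=\sum_d h_dx^d. \tag{1}$$

A subset of $E$ is a solution if and only if every $h_d$ vanishes at its indicator vector. Only $O(n^4)$ of the polynomials $h_d$ are nonzero. We list them by sorting the numbers $a-b$ for $a,b\in E$ together with the numbers $\pm d$ for $d\in D$. Their coefficients have absolute value at most $n^2$.

Let $0=e_0<e_1<\dots<e_t$ be the elements of $E\cap[0,L/2]$. These are the *deadlines*. Put
$$E_j=\{e_i,\ L-e_i: 0\le i\le j\},$$
so that $E_t=E$. A *node of depth $j$* is a map $v:E_j\to\{0,1\}$ with $v(0)=v(L)=1$. For $j<t$, its *children* are its extensions to $E_{j+1}$, of which there are at most four. The unique node of depth $0$ is the *root*.

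### 2.2 The relaxation

We use a degree-four moment relaxation in the sense of Lasserre [12]. A *pseudo-solution* for a node $v$ of depth $j$ is a linear functional $\lambda$ on the real polynomials of degree at most $4$ in the variables $p_e$, such that:

- **(R1)** $\lambda(1)=1$, and $\lambda(f^2)\ge0$ whenever $\deg f\le2$;
- **(R2)** $\lambda(h_dg)=0$ for every $d$, whenever $\deg g\le2$;
- **(R3)** $\lambda\big((p_e-v(e))g\big)=0$ for every $e\in E_j$, whenever $\deg g\le1$.

Identify $\lambda$ with the vector of its values on the $N=\binom{|E|+4}{4}=O(n^8)$ monomials of degree at most $4$. The pseudo-solutions for $v$ form a convex set $K(v)\subseteq\mathbb R^N$. Three facts follow directly from the definition.

- If $w$ is a child of $v$, then $K(w)\subseteq K(v)$.
- If the indicator vector of a solution extends $v$, then evaluation at that vector is a point of $K(v)\cap\{0,1\}^N$.
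- If $\lambda\in K(v)$, then
$$\lambda(p_ap_b)=v(a)v(b)\qquad\text{for all }a,b\in E_j. \tag{2}$$

Call $v$ *viable* if $K(v)\cap\mathbb Q^N\neq\emptyset$. The parent of a viable node is viable. Our main structural result is the following.

**Theorem 3.** *At each depth there are at most $n^\kappa$ viable nodes, where $\kappa=\log2/\log\varphi<1.441$.*

### 2.3 The pruning test

We do not need to decide whether a node is viable, or whether $K(v)$ is empty. A weaker test suffices, and it follows from a standard theorem.

A *separation oracle* for a polyhedron $\Pi\subseteq\mathbb R^N$ takes a point $y\in\mathbb Q^N$. It either asserts that $y\in\Pi$, or returns a nonzero rational vector $c$ with $c\cdot y>c\cdot y'$ for all $y'\in\Pi$. As usual, its answers must have polynomially bounded length.

**Theorem A** (Grötschel, Lovász and Schrijver [9, Theorem 6.4.1]; see also [17, Theorem 14.1]). *Let $\Pi\subseteq\mathbb R^N$ be a polyhedron that can be defined by rational linear inequalities, each of encoding length at most $\psi$. Given $N$, $\psi$ and a separation oracle for $\Pi$, a deterministic algorithm finds a rational point of $\Pi$ or reports that $\Pi$ is empty. Its running time, counting oracle calls, is polynomial in $N$ and $\psi$.*

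The polyhedron need not be full-dimensional, and its defining inequalities need not be known.

**Lemma 4.** *There is a deterministic procedure $\mathrm{Test}(v)$, running in time $n^{O(1)}$, that either returns a point of $K(v)\cap\mathbb Q^N$ or correctly reports that $K(v)\cap\{0,1\}^N=\emptyset$.*

*Proof.* We first separate exactly over $K(v)$. Taking $g$ to be a monomial in (R2) and (R3), we see that $K(v)$ is defined by $n^{O(1)}$ linear equations and the condition that a symmetric matrix $M(\lambda)$ be positive semidefinite. The entries of $M(\lambda)$ are the values $\lambda(mm')$, for monomials $m,m'$ of degree at most $2$.

Let $y\in\mathbb Q^N$. If $y$ violates one of the equations, that equation separates $y$ from $K(v)$. Otherwise, symmetric Gaussian elimination either confirms that $M(y)$ is positive semidefinite or finds a rational vector $q$ with $q^{\mathsf T}M(y)q<0$. In the first case $y\in K(v)$. In the second, the linear inequality $q^{\mathsf T}M(\lambda)q\ge0$ separates $y$ from $K(v)$. All this takes time polynomial in $n$ and the length of $y$.

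Now let
$$\Pi=\operatorname{conv}\big(K(v)\cap\{0,1\}^N\big)\subseteq K(v).$$
By Cramer's rule, the convex hull of any subset of $\{0,1\}^N$ can be defined by inequalities whose encoding length is bounded by a fixed polynomial in $N$ [9, Lemma 6.2.4]. So we may run the algorithm of Theorem A on $\Pi$ with $\psi=n^{O(1)}$. We handle each query $y$ as follows.

- If $y\in K(v)$, stop and return $y$.
- Otherwise, answer with a vector separating $y$ from $K(v)$. This vector also separates $y$ from $\Pi$.

Every answer we give is a valid answer of a separation oracle for $\Pi$. The computation is therefore an initial segment of a valid run, and takes polynomial time. If we never stop it, it either returns a rational point of $\Pi\subseteq K(v)$ or reports that $\Pi$ is empty. ∎

### 2.4 The sweep

Say that a node *passes* if Test returns a point. The algorithm is as follows.

1. Let $S_0$ consist of the root if the root passes, and let $S_0$ be empty otherwise.
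2. For $j=1,\dots,t$, let $S_j$ be the set of children of nodes in $S_{j-1}$ that pass.
3. Output the set $\{e\in E:v(e)=1\}$ for each $v\in S_t$.

*Proof of Theorem 1, assuming Theorem 3.* If a solution extends $v$, then $K(v)$ contains a $0/1$ point, so $v$ passes. Hence every solution is output. Conversely, let $v\in S_t$ and $\lambda\in K(v)$. By (2) and (R2), $h_d(v)=\lambda(h_d)=0$ for all $d$. Hence every output is a solution.

Every node that passes is viable, so $|S_j|\le n^\kappa$ for all $j$. Thus Test is called at most $1+4tn^\kappa=O(n^{2+\kappa})$ times. The distances themselves are needed only to construct the sets $E_j$ and the polynomials $h_d$, which takes $O(n^4\log n)$ additions, subtractions and comparisons. ∎

Sections 3–6 prove Theorem 3. The algorithm never computes the objects introduced there. We may assume that the root is viable, since otherwise no node is.

## 3. The profile records each decision

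The *profile* of a pseudo-solution $\lambda$ is the Laurent polynomial
$$G_\lambda(x)=\lambda\big(xP'(x)P(1/x)\big)=\sum_dG_{\lambda,d}\,x^d,\qquad G_{\lambda,d}=\sum_{\substack{a,b\in E\\a-b=d}}a\,\lambda(p_ap_b).$$
Here $\lambda$ is applied to each coefficient, and the prime denotes differentiation in $x$.

**Lemma 5.** *Let $v$ be a node of depth $j-1$, where $1\le j\le t$, and put $e=e_j$. A viable child $w$ of $v$ is determined by the bit $w(e)$. Moreover, there is a number $C_v$ such that, for every viable child $w$ and every $\lambda\in K(w)$,*
$$G_{\lambda,L-e}=e\,w(e)+C_v .$$

*Proof.* A pair $(a,b)\in E^2$ has $a-b=L-e$ exactly when $(L-a)+b=e$. Two such pairs are $(L-e,0)$ and $(L,e)$. Every other such pair has $0<b<e$ and $0<L-a<e$, and hence $a,b\in E_{j-1}$. So (R2) and (2) give
$$A_{L-e}=w(L-e)+w(e)+C',$$
$$G_{\lambda,L-e}=(L-e)\,w(L-e)+L\,w(e)+C'',$$
where $C'$ and $C''$ depend only on $v$. These equations also hold when $e=L/2$.

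The first equation determines $w(L-e)$ from $w(e)$. Substituting into the second gives the claim, with $C_v=(L-e)(A_{L-e}-C')+C''$. ∎

For a viable node $v$, let $\delta(v)$ be the dimension of the real affine hull of
$$\mathcal G(v)=\{G_\lambda:\lambda\in K(v)\cap\mathbb Q^N\}.$$

**Lemma 6.** *At each depth there are at most $2^{\delta(\mathrm{root})}$ viable nodes.*

*Proof.* By Lemma 5, a viable node $v$ has at most two viable children. Each such child $w$ satisfies $\mathcal G(w)\subseteq\mathcal G(v)$, so $\delta(w)\le\delta(v)$.

Suppose there are two, and let $e>0$ be as in Lemma 5. The coefficient of $x^{L-e}$ is constant on each $\mathcal G(w)$ but not on $\mathcal G(v)$. Hence $\delta(w)\le\delta(v)-1$ for both children.

In every case, $\sum_w2^{\delta(w)}\le2^{\delta(v)}$, where $w$ ranges over the viable children of $v$. By induction, the sum of $2^{\delta(v)}$ over the viable nodes of any one depth is at most $2^{\delta(\mathrm{root})}$. Each term of that sum is at least $1$. ∎

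It remains to show that $\delta(\mathrm{root})\le\log n/\log\varphi$.

## 4. Semidefiniteness makes the residues real

Put $Q(x)=x^LA(x)$. This is a monic integer polynomial of degree $2L$ with $Q(0)=1$. Let $Z\subset\mathbb C\setminus\{0\}$ be its set of distinct roots, and let $\mu_z$ be the multiplicity of $z$. Since $A(x)=A(1/x)$, the set $Z$ is closed under $z\mapsto1/z$, and $\mu_{1/z}=\mu_z$.

Fix a pseudo-solution $\lambda$ and extend it $\mathbb C$-linearly. For a complex polynomial $f$ in the variables $p_e$, let $\bar f$ be obtained by conjugating its coefficients. On complex polynomials of degree at most $2$, define
$$\langle f,g\rangle=\lambda(f\bar g),\qquad \|f\|^2=\langle f,f\rangle .$$
If $f$ has real part $f_1$ and imaginary part $f_2$, then $f\bar f=f_1^2+f_2^2$. So by (R1) this Hermitian form is positive semidefinite, and it satisfies the Cauchy–Schwarz inequality.

For complex linear forms $\xi,\eta,\xi',\eta'$, the definition gives
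$$\langle\xi'\eta',\xi\eta\rangle=\langle\xi'\bar\eta,\ \xi\overline{\eta'}\rangle\qquad\text{and}\qquad\|\xi\bar\eta\|=\|\xi\eta\|.$$
Cauchy–Schwarz then yields the exchange inequality
$$|\langle\xi'\eta',\xi\eta\rangle|\le\|\xi'\eta\|\,\|\xi\eta'\|. \tag{3}$$

**Lemma 7.** *For every pseudo-solution $\lambda$ there are real numbers $\alpha_z$, $z\in Z$, such that*
$$\frac{G_\lambda(x)}{xA(x)}=\sum_{z\in Z}\frac{\alpha_z}{x-z} \tag{4}$$
*and*
$$\alpha_z+\alpha_{1/z}=\mu_z\qquad\text{for all }z\in Z. \tag{5}$$

For a true solution, the left side of (4) is $P'/P$, and $\alpha_z$ is the multiplicity of $z$ as a root of $P$.

*Proof.* Fix $z\in Z$ and write $\mu=\mu_z$. Expand in a local parameter $y$:
$$P(z+y)=\sum_{i\ge0}\xi_iy^i,\qquad P\Big(\frac1{z+y}\Big)=\sum_{j\ge0}\eta_jy^j,\qquad A(z+y)=\sum_{r\ge0}c_ry^r .$$
The $\xi_i$ and $\eta_j$ are complex linear forms in the variables $p_e$. Also $c_r=0$ for $r<\mu$, and $c_\mu\ne0$.

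By (1), the polynomial $\sum_{i+j=r}\xi_i\eta_j-c_r$ is a complex linear combination of the $h_d$. So (R2) gives
$$\sum_{i+j=r}\langle\xi_i\eta_j,g\rangle=c_r\,\overline{\lambda(g)}\qquad\text{whenever }\deg g\le2. \tag{6}$$

We claim that
$$\|\xi_i\eta_j\|^2=c_{i+j}\,\overline{\lambda(\xi_i\eta_j)}\qquad\text{whenever }i+j\le\mu. \tag{7}$$
We use induction on $r=i+j$, following the pattern of Armendariz's argument for reduced rings [2]. Since $r\le\mu$, the induction hypothesis gives $\|\xi_k\eta_l\|=0$ whenever $k+l<r$. Suppose that $i'+j'=r$ and $i'\ne i$. Then one of $i'+j$ and $i+j'$ is less than $r$, so (3) gives $\langle\xi_{i'}\eta_{j'},\xi_i\eta_j\rangle=0$. Taking $g=\xi_i\eta_j$ in (6) now proves (7). When $r=0$ there is no such pair $(i',j')$, so the same argument starts the induction.

If $i+j<\mu$, then (7) gives $\|\xi_i\eta_j\|=0$, and hence $\lambda(\xi_i\eta_j)=\langle\xi_i\eta_j,1\rangle=0$. If $i+j=\mu$, conjugating (7) gives
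$$\frac{\lambda(\xi_i\eta_j)}{c_\mu}=\frac{\|\xi_i\eta_j\|^2}{|c_\mu|^2}\in\mathbb R .$$
Therefore, at $x=z+y$,
$$\frac{G_\lambda(x)}{x}=\sum_{i\ge1,\ j\ge0}i\,\lambda(\xi_i\eta_j)\,y^{i+j-1}=c_\mu\alpha_z\,y^{\mu-1}+O(y^\mu),$$
where
$$\alpha_z=\sum_{i+j=\mu}i\,\frac{\|\xi_i\eta_j\|^2}{|c_\mu|^2}\in\mathbb R .$$
So the function $R(x)=G_\lambda(x)/(xA(x))$ has at most a simple pole at $z$, with real residue $\alpha_z$.

The only pair with $a-b=-L$ has $a=0$, so $G_{\lambda,-L}=0$. Hence $x^{L-1}G_\lambda(x)$ is a polynomial of degree at most $2L-1$. Since $R=x^{L-1}G_\lambda/Q$ and $\deg Q=2L$, the partial fraction expansion of $R$ is exactly (4).

For (5), exchange $a$ and $b$ in the sum defining $G_{\lambda,-d}$. This gives
$$G_{\lambda,d}-G_{\lambda,-d}=\sum_{a-b=d}(a-b)\,\lambda(p_ap_b)=d\,A_d .$$
Thus $G_\lambda(x)-G_\lambda(1/x)=xA'(x)$. Dividing by $xA(x)$, we get
$$R(x)-x^{-2}R(1/x)=\frac{A'(x)}{A(x)} .$$
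By (4), the residue of $-x^{-2}R(1/x)$ at $z$ is $\alpha_{1/z}$. The residue of $A'/A$ at $z$ is $\mu_z$. This proves (5). ∎

We also need a bound on the roots.

**Lemma 8.** *If a pseudo-solution exists, then $\sum_{z\in Z}\big|\log|z|\big|\le2\log n$.*

*Proof.* For $|x|=1$, the linear form $P(1/x)$ is the conjugate of $P(x)$. So (1) and (R2) give $A(x)=\|P(x)\|^2\ge0$. Thus $|Q|=A$ on the unit circle, and its mean there is $A_0=n$. Since $Q$ is monic, Jensen's formula and the concavity of the logarithm give
$$\sum_{|z|>1}\mu_z\log|z|=\int_0^1\log\big|Q(\exp(2\pi\mathrm i\theta))\big|\,d\theta\le\log n .$$
The roots inside the circle are the inverses of those outside, and every $\mu_z$ is at least $1$. ∎

## 5. Few non-reciprocal factors over the totally real numbers

Let $\Omega\subset\mathbb C$ be the splitting field of $Q$, let $\Gamma=\operatorname{Gal}(\Omega/\mathbb Q)$, and put
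$$T=\{\beta\in\Omega:\ \sigma(\beta)\in\mathbb R\text{ for all }\sigma\in\Gamma\}.$$
This is a subfield of $\mathbb R$, and each $\sigma\in\Gamma$ maps it onto itself.

Let $\mathcal F$ be the set of distinct monic irreducible factors of $Q$ in $T[x]$. Their root sets $Z(F)$ partition $Z$. Each $Z(F)$ is closed under complex conjugation, because $T\subset\mathbb R$. The group $\Gamma$ permutes $\mathcal F$ by acting on coefficients.

For $F\in\mathcal F$, put
$$F^\dagger(x)=x^{\deg F}F(1/x)/F(0).$$
This polynomial is monic and irreducible over $T$, and its roots are the inverses of those of $F$. So $F\mapsto F^\dagger$ is an involution of $\mathcal F$, and it commutes with $\Gamma$. The set of *non-reciprocal* factors
$$\mathcal N=\{F\in\mathcal F:F\ne F^\dagger\}$$
is therefore $\Gamma$-invariant and has even size. Write $|\mathcal N|=2s$.

We bound $s$ by the Blaschke product method of Smyth [19] and Schinzel [16].

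**Lemma 9.** *Let $Y\subset\mathbb C\setminus\{0\}$ be finite and closed under complex conjugation, and put $\tau=\sum_{z\in Y}\big|\log|z|\big|$. Suppose that, for some $k\ge1$,*
$$U(x):=\prod_{z\in Y}\frac{1-x/z}{1-zx}=1+\gamma x^k+O(x^{k+1}).$$
*Then $|\gamma|\le2\sinh\tau$.*

*Proof.* We first recall a classical coefficient bound. Let $B(x)=1+\sum_{m\ge1}B_mx^m$ be holomorphic in the unit disc, with $|B|\le\exp\rho$ there. Put $B_0=1$ and
$$H(y)=\exp(-\rho)\sum_{m\ge0}B_{km}y^m .$$
Averaging $B(\omega x)$ over the $k$-th roots of unity $\omega$ shows that $|H|\le1$ in the disc. The Schwarz–Pick inequality $|H'(0)|\le1-|H(0)|^2$ then gives
$$|B_k|\le2\sinh\rho. \tag{8}$$

For $0<|\zeta|<1$, put
$$b_\zeta(x)=\frac{1-x/\zeta}{1-\bar\zeta x}=\frac1\zeta\cdot\frac{\zeta-x}{1-\bar\zeta x}.$$
This function is holomorphic in the disc, is bounded there by $1/|\zeta|$, and has $b_\zeta(0)=1$.

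Since $Y$ is closed under conjugation, $U(x)=\prod_{z\in Y}(1-x/z)/(1-\bar zx)$. The factor belonging to $z$ equals $1$ if $|z|=1$, equals $b_z$ if $|z|<1$, and equals $1/b_{1/\bar z}$ if $|z|>1$. Hence $U=B^-/B^+$, where
$$B^-=\prod_{z\in Y,\ |z|<1}b_z,\qquad B^+=\prod_{z\in Y,\ |z|>1}b_{1/\bar z}.$$

Let $\tau^-$ and $\tau^+$ be the contributions to $\tau$ of the points inside and outside the unit circle. Then $B^\pm(0)=1$, and $|B^\pm|\le\exp\tau^\pm$ in the disc. Comparing coefficients of $x^k$ in $B^-=UB^+$ gives $\gamma=B^-_k-B^+_k$. By (8),
$$|\gamma|\le2\sinh\tau^-+2\sinh\tau^+\le2\sinh(\tau^-+\tau^+)=2\sinh\tau .\qquad∎$$

**Lemma 10.** *If a pseudo-solution exists, then $s\le\log n/\log\varphi$.*

*Proof.* Assume $s\ge1$. For $F\in\mathcal N$, let $U_F$ and $\tau_F$ be the function and the number that Lemma 9 associates with $Y=Z(F)$.

Every $z\in Z$ and its inverse are roots of the monic integer polynomial $Q$. So the Taylor coefficients of $U_F$ at $0$ are algebraic integers in $\Omega$. Since $F\ne F^\dagger$, the set $Z(F)$ is not closed under inversion, and so $U_F\ne1$. Let $\gamma_F$ be the first nonzero Taylor coefficient of $U_F-1$. Lemma 9 gives
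$$0<|\gamma_F|\le2\sinh\tau_F .$$
In particular, $\tau_F>0$.

Applying $\sigma\in\Gamma$ to the coefficients of $U_F$ gives $U_{\sigma F}$, so $\sigma(\gamma_F)=\gamma_{\sigma F}$. Hence $\prod_{F\in\mathcal N}\gamma_F$ is a nonzero algebraic integer fixed by $\Gamma$. It is therefore a nonzero rational integer, and has absolute value at least $1$.

The function $\tau\mapsto\log(2\sinh\tau)$ is increasing and concave for $\tau>0$. Lemma 8 gives $\sum_{F\in\mathcal N}\tau_F\le2\log n$. Consequently
$$0\le\frac1{2s}\sum_{F\in\mathcal N}\log|\gamma_F|\le\frac1{2s}\sum_{F\in\mathcal N}\log(2\sinh\tau_F)\le\log\Big(2\sinh\frac{\log n}{s}\Big).$$
Since $2\sinh(\log\varphi)=\varphi-1/\varphi=1$, it follows that $(\log n)/s\ge\log\varphi$. ∎

## 6. Proof of Theorem 3

Let $\lambda$ be a rational pseudo-solution for the root, and let $\alpha_z$ be the numbers given by Lemma 7.

Because $\lambda$ is rational, the left side of (4) lies in $\mathbb Q(x)$. Its partial fraction expansion is unique and is defined over $\Omega$. Hence $\alpha_z\in\Omega$, and
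$$\sigma(\alpha_z)=\alpha_{\sigma(z)}\qquad\text{for all }\sigma\in\Gamma,\ z\in Z. \tag{9}$$
By Lemma 7, the right side of (9) is always real. Therefore $\alpha_z\in T$ for every $z\in Z$.

Suppose $z$ and $z'$ are roots of the same $F\in\mathcal F$. Since $F$ is irreducible over $T$, some $\sigma\in\operatorname{Gal}(\Omega/T)$ maps $z$ to $z'$. Then (9) gives $\alpha_{z'}=\sigma(\alpha_z)=\alpha_z$. So $\alpha_z$ takes a single value $\alpha_F$ on $Z(F)$, and (4) becomes
$$G_\lambda(x)=\sum_{F\in\mathcal F}\alpha_F\,\frac{xA(x)F'(x)}{F(x)} .$$
The real Laurent polynomials $xAF'/F$ do not depend on $\lambda$.

Let $\mu_F$ be the multiplicity of $F$ in $Q$. By (5),
$$\alpha_F+\alpha_{F^\dagger}=\mu_F .$$
If $F=F^\dagger$, this fixes $\alpha_F=\mu_F/2$, independently of $\lambda$. Each of the $s$ pairs $\{F,F^\dagger\}\subseteq\mathcal N$ contributes at most one free parameter. Thus all of $\mathcal G(\mathrm{root})$ lies in one real affine space of dimension at most $s$. By Lemma 10,
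$$\delta(\mathrm{root})\le s\le\frac{\log n}{\log\varphi}.$$
By Lemma 6, each depth has at most $2^{\log n/\log\varphi}=n^\kappa$ viable nodes. This proves Theorem 3, and with it Theorem 1. ∎

## 7. Proof of Corollary 2

Both parts use the standard device of replacing the data by integers with the same short additive relations; compare [6].

**(a)** The sets $E_j$ and the polynomials $h_d$ make sense for real $D$, with $d$ ranging over the reals. The solutions are still the common $0/1$ zeros of the $h_d$. Up to the names of the variables and equations, these data are determined by the signs (positive, zero or negative) of all expressions
$$\pm d_1\pm\dots\pm d_r,\qquad r\le4,\quad d_1,\dots,d_r\in D,$$
with repetitions allowed.

Prescribing these signs gives a finite system of homogeneous linear equations and strict inequalities with integer coefficients, and $D$ satisfies it. Rational points are dense in the subspace defined by the equations. So the system has a rational solution and, after scaling, a solution $D'$ in positive integers.

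The algorithm performs the same computation on $D$ as on $D'$. By Theorem 1, it lists all common $0/1$ zeros of the $h_d$ within the stated bounds. The multiset $D'$ is never computed.

**(b)** Reject unless $V=-V$. Let $W$ be the largest absolute value of a coordinate of a vector in $V$, and put
$$\ell(y)=\sum_{i=1}^k y_i(2W+1)^{i-1}.$$
This linear map is injective on $\{-W,\dots,W\}^k$, and its values there have polynomial length. Let $D$ be the multiset of positive values of $\ell$ on $V$. It has $\binom n2$ elements.

Suppose $X$ has difference multiset $V$. Translate $X$ so that the point minimizing $\ell$ is $0$. Then $X\subseteq V\cup\{0\}$, and $\ell(X)$ is a solution for $D$. So it suffices to list all solutions for $D$ by Theorem 1, pull each one back to $V\cup\{0\}$, and keep those whose difference multiset is $V$. ∎
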